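\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newtheorem{Observation}[Theorem]{Observation}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{MainClaim}[Theorem]{Main Claim}
\newtheorem{CrucialClaim}[Theorem]{Crucial Claim}
\newtheorem{Conclusion}[Theorem]{Conclusion}

\newcommand{\cf}{{\rm cf}}
\newcommand{\Dom}{{\rm Dom}}
\newcommand{\Rang}{{\rm Rang}}
\newcommand{\Un}{{\rm Un}}
\newcommand{\Add}{{\rm Add}}
\newcommand{\Coll}{{\rm Coll}}
\newcommand{\tp}{{\rm tp}}
\newcommand{\bdd}{{\rm bdd}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\ind}{\downarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{{\bf t}}
\newcommand{\bw}{{\bf w}}
\newcommand{\KK}{{\cal K}}
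\newcommand{\HH}{{\cal H}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\cat}{{}^\frown}

\begin{document}

\title{Universal models at the successor of a singular cardinal:
the exact dividing line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We build models in which $\mu$ is a strong limit singular cardinal,
$2^\mu>\mu^+$, and a complete theory $T$ of size $<\mu$ has a universal
model of size $\mu^+$ if and only if $T$ is simple and
$\kappa(T)\le\cf(\mu)$. From a supercompact cardinal this is done for any
cofinality and with $2^\mu$ arbitrarily large.

It is also done for $\mu=\aleph_\omega$, where the theories in question are
exactly the supersimple ones. For $2^{\aleph_\omega}=\aleph_{\omega+2}$ we
need only a cardinal $\kappa$ with $o(\kappa)=\kappa^{++}$, which is optimal.
\end{abstract}

\section{Introduction}

A model of a complete theory is universal in $\lambda$ if it has size
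$\lambda$ and all models of the theory of that size embed into it
elementarily. Such models exist whenever $2^{<\lambda}=\lambda>|T|$. We
study the case $\lambda=\mu^+<2^\mu$, with $\mu$ a strong limit singular.
D\v zamonja and Shelah \cite{DjSh} obtained, from a supercompact cardinal,
such a $\mu$ of cofinality $\aleph_0$ with $2^{\mu^+}$ large and with
$\mu^{++}$ graphs on $\mu^+$ into which all the others embed. Their theorem
was carried to uncountable cofinality in \cite{CDMMS}, to $\aleph_\omega$ in
\cite{CDM} and to $\aleph_{\omega_1}$ in \cite{Davis}. The work closest to
ours is that of Po\'or and Shelah \cite{PoSh}. Again from a supercompact,
they obtained a single universal graph in a prescribed regular cardinal
between $\mu$ and $2^\mu$, for a large $\mu$ of any cofinality.

These results concern graphs. It is asked in \cite{DjSh} which other
theories can be treated, and in \cite{PoSh} what happens for triangle-free
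graphs, for $T_{\rm feq}$ and for simple theories. In the models of this
paper the question is decided for every theory of size $<\mu$:
\begin{center}
{\em $T$ has a universal model in $\mu^+$ iff $T$ is simple and
$\kappa(T)\le\cf(\mu)$.}
\end{center}
This is Theorem \ref{main}. For countable theories the dividing line is
therefore simplicity when $\cf(\mu)>\aleph_0$, and supersimplicity when
$\cf(\mu)=\aleph_0$. We can take $\mu=\aleph_\omega$, and then the exact
consistency strength is $o(\kappa)=\kappa^{++}$. The positive half covers
the random graph, and also the random hypergraphs, the generic
tetrahedron-free hypergraph, pseudofinite fields and the completions of
ACFA. The negative half covers triangle-free graphs, $T^*_{\rm feq}$ and
linear orders. D\v zamonja and Shelah noted that in their model the random
graph behaves better than a stable unsuperstable theory, and took this as a
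warning about the use of such cardinals in classification. In our models
this phenomenon is an instance of a classical dividing line.

The method is to force, while $\kappa$ is still inaccessible, one universal
object: a labelling of the pairs from $\kappa^+$, whose labels may mention
other vertices. After $\kappa$ is made singular, this object yields copies
of all colourings of $[\kappa^+]^{<\omega}$ which overlap in a tree-like way.
The independence theorem amalgamates models along such overlaps. The
negative half uses a guessing of clubs for NSOP$_1$ theories, and a
three-sided amalgamation of forcing conditions for the rest.

Several ideas come from earlier work. Our forcing is a variant of those of
Shelah \cite{Sh175a} and Mekler \cite{Mekler}. Reading Prikry names off a
universal colouring with $\kappa$ colours is the idea of \cite{PoSh}. There
the measure has to be $\kappa^{++}$-directed modulo bounded sets, while we
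show that normality suffices at $\kappa^+$. The renaming of coordinates in
\S\ref{sing} is modelled on Ben Shalom's treatment \cite{BS} of Woodin's
construction for Cohen forcing. Small universal families for simple theories
at successors of regulars are due to Shelah \cite{Sh500}, and a related use
of the independence theorem at a successor cardinal appears in \cite{MaSh}.
Claims \ref{long} and \ref{tp2} adapt the invariants of Kojman and Shelah
\cite{KjSh}; see also \cite{Sh1164}, and the argument in \cite{PoSh} against
universal colourings with $\mu$ colours.

The negative half is proved for the models built here and is not claimed in
ZFC. We do not treat cardinals strictly between $\mu^+$ and $2^\mu$, or the
optimal hypothesis for uncountable cofinality.

The forcing is developed in \S\ref{frame}. In \S\ref{sing} we keep $\kappa$
measurable and then make it singular. The theorem is stated and proved in
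\S\ref{models}.

\begin{Notation}
In forcing, $p\le q$ means that $q$ is stronger. The letter $\Theta$ denotes
a large regular cardinal. Theories are complete and have infinite models.
For a regular $\theta$, the inequality $\kappa(T)\le\theta$ means that every
complete type in finitely many variables does not fork over some subset of
its domain of size $<\theta$. Nonforking is denoted by $\ind$.
\end{Notation}

\section{A framework for forcing a universal labelling}\label{frame}

In this section $\kappa$ is inaccessible.

\begin{Definition}
A {\em label over} a set $A$ is a pair $v=(\iota,\bar z)$ with
$\iota<\kappa$ and $\bar z\in{}^{<\kappa}A$. The {\em trivial} label is
$(0,\emptyset)$. If $f$ is defined at all entries of $\bar z$, we write
$f(v)=(\iota,f\circ\bar z)$.

A {\em labelling} $\ell$ of a well-ordered set $A$ assigns to each pair
$x\le y$ from $A$ a label over $\{z\in A:z<y\}$. An {\em embedding} of $\ell$
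into $\ell'$ is a strictly increasing $f$ with
$\ell'(f(x),f(y))=f(\ell(x,y))$. We write $\Un(\kappa)$ if some labelling of
$\kappa^+$ embeds every labelling of $\kappa^+$.
\end{Definition}

\begin{Definition}
A {\em vertex} is an element of $\kappa^+\times\kappa$, ordered
lexicographically. Its {\em level} is its first component. A
{\em precondition} is a tuple
$p=(u^p,\ell^p,w^p,\langle f^p_\alpha:\alpha\in w^p\rangle)$, where
\begin{description}
\item{(i)} $u^p$ is a set of $<\kappa$ vertices and $\ell^p$ is a partial
labelling of $u^p$,
\item{(ii)} $w^p$ is a set of size $<\kappa$, whose members are called
{\em coordinates},
\item{(iii)} $f^p_\alpha$ is a partial function from $\kappa^+$ to $u^p$, and
$f^p_\alpha(\eps)$ has level $\eps$.
\end{description}
Let $R^p_\alpha=\Rang(f^p_\alpha)$. We say that $\alpha$ {\em covers} a pair
$a\le b$ if $a,b\in R^p_\alpha$. Put $p\le q$ if $q$ includes $p$
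componentwise and
\[
\mbox{the sets }R^q_\alpha\setminus R^p_\alpha\ (\alpha\in w^p)
\mbox{ are pairwise disjoint and disjoint from }u^p.
\]
This is a partial order. Unions are taken componentwise. We obtain
$p|\delta$ by deleting the vertices of level $\ge\delta$, and $p|(Z,\delta)$
by also deleting the coordinates outside $Z$. Both operations preserve $\le$.
\end{Definition}

\begin{Definition}
The data of a {\em template} $\bt$ are:
\begin{description}
\item{(a)} a set $Y$ of coordinates and sets $S_\alpha\subseteq\kappa^+$ for
$\alpha\in Y$; a pair $(\alpha,\eps)$ with $\eps\in S_\alpha$ is a {\em slot}
of level $\eps$,
\item{(b)} for $\zeta\le\eps$ in $S_\alpha$, a set $I_\alpha(\zeta,\eps)$ of
{\em rules} $(r,v)$, where $r$ is a precondition and $v$ is a label over
$S_\alpha\cap\eps$,
\item{(c)} for each slot $s=(\alpha,\eps)$, a pair $B_s=(Z_s,\delta_s)$ with
$Z_s\subseteq Y$ and $\delta_s\le\eps$.
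\end{description}
A {\em draft} is a precondition $p$ with $w^p\subseteq Y$ and
$\Dom(f^p_\alpha)\subseteq S_\alpha$ such that
\begin{description}
\item{(D1)} if the pair $f^p_\alpha(\zeta)\le f^p_\alpha(\eps)$ is labelled,
then its label is $f^p_\alpha(v)$ for some $(r,v)\in I_\alpha(\zeta,\eps)$
with $r\le p$,
\item{(D2)} an unlabelled pair is covered by at most one coordinate.
\end{description}
The slot $(\alpha,\eps)$ is {\em filled} if $\eps\in\Dom(f^p_\alpha)$. A
{\em condition} is a draft with all pairs labelled, and $P=P(\bt)$ is the set
of conditions.

A {\em box} is a pair $B=(Z,\delta)$ with $Z\subseteq Y$ and
$\delta\le\kappa^+$, such that $S_\alpha\cap S_\beta\subseteq\delta$ for
distinct $\alpha,\beta\in Z$, and $Z_s\subseteq Z$ for every slot
$s\in Z\times\delta$. Let $P_B=\{p\in P:p|B=p\}$. We require of a template:
\begin{description}
\item{$(*)$} for each slot $s=(\alpha,\eps)$, the pair $B_s$ is a box, and
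the first components of the rules in each $I_\alpha(\zeta,\eps)$ form a
predense subset of $P_{B_s}$.
\end{description}
A template is {\em small} if all $Z_s$, and all $S_\alpha\cap S_\beta$ for
$\alpha\ne\beta$, have size $\le\kappa$.

A {\em subtemplate} retains some coordinates and an initial segment of each
of their sets $S_\alpha$, with the same rules and the same $B_s$. With each
slot $s$ it must retain all coordinates and slots of $B_s$. It is a template,
since $P_{B_s}$ is unchanged.
\end{Definition}

\begin{Observation}\label{glue}
Let $\bt$ be a template.
\begin{description}
\item{(1)} The union of a directed set of $<\kappa$ drafts is a draft above
each of them, and similarly for conditions.
\item{(2)} A draft may be extended to a draft by adding a coordinate, by
adding a vertex, or by filling an empty slot with any new vertex of the
right level.
\item{(3)} If $p$ is a draft, so is $p|\delta$. If $q=q|\delta$ is a draft
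above $p|\delta$, then $p\cup q$ is a draft above $p$, and
$(p\cup q)|\delta=q$.
\item{(4)} Let $q_0,\dots,q_m$ be conditions whose vertex sets form a
$\Delta$-system. If their union $q$ is a precondition above each of them,
then $q$ is a draft.
\item{(5)} If $B$ is a box and $p\in P$, then $p|B\in P_B$ and $p|B\le p$.
If $p|B\le q\in P_B$, then $p\cup q$ is a draft above $p$ and $q$.
\end{description}
\end{Observation}

\begin{proof}
Let $B=(Z,\delta)$ be a box and $p$ a precondition with
$\Dom(f^p_\alpha)\subseteq S_\alpha$. The sets $S_\alpha\setminus\delta$ for
$\alpha\in Z$ are pairwise disjoint, so $p|B\le p$. Consequently,
\begin{equation}\label{loc}
\mbox{if }r=r|B\mbox{ and }\delta'\ge\delta,\mbox{ then }\quad
r\le p\iff r\le p|B\iff r\le p|\delta'.
\end{equation}
Items (1) and (2) are immediate.

(3) By (\ref{loc}), $p|\delta$ is a draft, and $p\cup q$ satisfies (D1) and
(D2) below level $\delta$. Clearly $p\le p\cup q$. Consider $a\le b$ with $b$
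of level $\ge\delta$. Only coordinates in $w^p$ can cover this pair. If
$a\in u^p$, the pair has the same label, if any, and the same covering
coordinates as in $p$. Otherwise it is unlabelled, and $a$ is in the range of
at most one coordinate from $w^p$.

(4) For $\alpha\in w^{q_k}$ we have $R^q_\alpha\cap u^{q_k}=R^{q_k}_\alpha$.
Suppose that $\alpha$ covers $a,b$ in $q$, say $a\in R^{q_k}_\alpha$ and
$b\in R^{q_l}_\alpha$. If the pair is labelled, it lies in one of the vertex
sets, and hence in $u^{q_k}$ or in $u^{q_l}$. So (D1) is inherited. If it is
unlabelled, then $a$ is outside the root, so $k$ depends only on $a$. Now
$b\in R^q_\alpha\setminus R^{q_k}_\alpha$ determines $\alpha$.

(5) The first assertion follows from (\ref{loc}). The inequality
$p\le p\cup q$ follows from $p|B\le q$. The points which $p$ adds to the
ranges of $q$ have level $\ge\delta$, so $q\le p\cup q$. Apply (4).
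\end{proof}

\begin{Claim}\label{complete}
Every draft $p=p|\delta$ extends to a condition $q=q|\delta$.
\end{Claim}

\begin{proof}
We use induction on $\delta$. It suffices to extend $p$ to a draft, with
levels $<\delta$, in which one given unlabelled pair is labelled. For then by
\ref{glue}(1) we can label all pairs from $u^p$, and repeat this $\omega$
times.

If no coordinate covers the pair, give it the trivial label. Otherwise it is
$f^p_\alpha(\zeta)\le f^p_\alpha(\eps)$ for a unique $\alpha$, and
$\eps<\delta$. By induction extend $p|\eps$ to a condition $q=q|\eps$. Let
$B=B_{(\alpha,\eps)}$. By $(*)$ there are $(r,v)\in I_\alpha(\zeta,\eps)$ and
$q'\in P_B$ above $r$ and $q|B$. By \ref{glue}(5), \ref{glue}(3) and
(\ref{loc}), the union $p\cup q\cup q'$ is a draft above $p$ and $r$. In it
our pair is still unlabelled. Use new vertices to put all entries of $v$ into
the domain of $f_\alpha$, and label the pair by $f_\alpha(v)$.
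\end{proof}

\begin{Claim}\label{cc}
If $\bt$ is small, then $P$ is $(<\kappa)$-directed-closed and $\kappa^+$-cc.
Any $\kappa$ maximal antichains are predense subsets of $P_B$ for one box $B$
of size $\le\kappa$, which may be taken to contain any given $\kappa$
coordinates and levels.
\end{Claim}

\begin{proof}
Closure is \ref{glue}(1). Take $X\prec\HH(\Theta)$ of size $\kappa$, closed
under $(<\kappa)$-sequences, with $\kappa\subseteq X$, and containing $\bt$
and each of the given objects. Then $B=(X\cap Y,X\cap\kappa^+)$ is a box and
$P_B=P\cap X$. If $A\in X$ is a maximal antichain, then $A\cap X$ is predense
in $P_B$ by elementarity. By \ref{glue}(5) and Claim \ref{complete} it is
predense in $P$. So $A\subseteq X$.
\end{proof}

The next fact is well known (see \cite{Tod} for such Kurepa families). It is
needed only to reduce the large cardinal hypothesis.

\begin{Fact}\label{kurepa}
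Let $\chi=\kappa^{+n}$ with $n<\omega$. There is a cofinal family
$\KK\subseteq[\chi]^{\le\kappa}$, containing the singletons, such that
$|\{X\cap X':X'\in\KK\}|\le\kappa$ for every $X\in\KK$.
\end{Fact}

\begin{proof}
Fix bijections $b_\gamma:|\gamma|\to\gamma$. Consider the sets
$X\in[\chi]^\kappa$ which include $\kappa$ and are closed under successors,
under countable suprema, and under $b_\gamma$ and $b_\gamma^{-1}$ for
$\gamma\in X$. They form a cofinal family closed under intersections.

Such an $X$ is determined by the ordinals $\sup(X\cap\kappa^{+k})$ for
$1\le k\le n$. Indeed, suppose that $X$ and $X'$ agree below
$\kappa^{+(k-1)}$ and have the same supremum $\rho$ in $\kappa^{+k}$. Then
$\cf(\rho)>\omega$, so $X\cap X'$ is unbounded in $\rho$. For
$\gamma\in X\cap X'\cap\rho$ we have
$X\cap\gamma=b_\gamma[X\cap|\gamma|]=X'\cap\gamma$.

Hence $X$ has at most $\kappa$ subsets in the family. Now add the singletons.
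\end{proof}

For $X\in\KK$ let $e_X$ be its increasing enumeration. The {\em type} of $X$
is the pair $(\Dom(e_X),\{e_X^{-1}[X']:X'\in\KK\})$. It is an element of
$\HH(\kappa^+)$.

\begin{MainClaim}\label{exist}
Suppose that $2^\kappa=\kappa^+$ and that $2^{\kappa^+}=\chi$ is regular.
Then there is a small template $\bt$ with $Y=\chi$, in which each $S_\alpha$
is the range of an increasing $h_\alpha:\kappa^+\to\kappa^+$, and:
\begin{description}
\item{(1)} $P$ forces $\Un(\kappa)$ and $2^\kappa=2^{\kappa^+}=\chi$.
\item{(2)} For any maximal antichains $A_\nu$ ($\nu<\kappa$) there is
$\alpha$ such that each $A_\nu$ is the set of first components of
$I_\alpha(h_\alpha(\nu),h_\alpha(\nu))$.
\item{(3)} Suppose that $\chi=\kappa^{+n}$. Then each slot $s$ is a slot of
highest level in a subtemplate $\bt_s$ with coordinates in some $X_s\in\KK$,
so that the following holds. Let $\bar\bt_s$ be $\bt_s$ with its coordinates
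renamed by $e_{X_s}^{-1}$. The {\em shape} of $s$ is the pair consisting of
$\bar\bt_s$ and the type of $X_s$. For each $\xi<\kappa^+$, the slots of
level $<\xi$ have at most $\kappa$ shapes.
\end{description}
\end{MainClaim}

\begin{proof}
The branches of ${}^{<\kappa^+}2$ give unbounded sets
$S^0_\alpha\subseteq\kappa^+$ ($\alpha<\chi$) with pairwise bounded
intersections. A {\em nice name} $\tau$ assigns to each $x\le y<\kappa^+$ a
function $\tau(x,y)$ from a maximal antichain to labels over $y$. There are
$\chi$ candidates for nice names. List them so that each occurs cofinally
often.

Suppose that the template is defined on the coordinates below $\alpha$, with
forcing $P_\alpha$. Let $\tau$ be the $\alpha$-th candidate if that is a nice
name for $P_\alpha$, and any nice name otherwise. By recursion on
$y<\kappa^+$ choose increasing boxes $B^y=(Z^y,\delta^y)$ of size
$\le\kappa$, with $Z^y\subseteq\alpha$, as in Claim \ref{cc} for the
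antichains $\Dom(\tau(x,y))$, $x\le y$. Choose
$h_\alpha(y)\in S^0_\alpha$ above $\delta^y$ and above the earlier values.
The slot $s=(\alpha,h_\alpha(y))$ gets the box $B^y$ and the rules
\[
I_\alpha(h_\alpha(x),h_\alpha(y))=\{(r,h_\alpha(v)):\tau(x,y)(r)=v\}.
\]
Later coordinates do not change $P_{B^y}$, so $(*)$ is maintained.

For (3), let $\bt_s$ consist of the coordinates and slots of $B^y$, together
with $\alpha$ and the slots $(\alpha,h_\alpha(x))$ for $x\le y$. Pick
$X_s\supseteq Z^y\cup\{\alpha\}$ before choosing $h_\alpha(y)$. With a
placeholder for the ordinal $h_\alpha(y)$, the shape of $s$ is then an
element of $\HH(\kappa^+)$ that is already known. Choose $h_\alpha(y)$ also
above its index in a fixed enumeration of $\HH(\kappa^+)$ of length
$\kappa^+$. This gives (3).

Each $(\alpha,\kappa^+)$ is a box, so $P_\alpha$ is a complete suborder of
$P$ by \ref{glue}(5). A nice name for $P$ mentions at most $\kappa^+$
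coordinates, so it is used at some stage $\alpha$. This gives (2).

By \ref{glue}(2) and Claim \ref{complete}, a generic filter labels all pairs
of vertices and fills all slots. By (D1), $f_\alpha\circ h_\alpha$ embeds the
labelling named at stage $\alpha$ into the generic one. The vertices have
order type $\kappa^+$, so $\Un(\kappa)$ holds. By density, the second
components of the functions $f_\alpha\circ h_\alpha\rest\kappa$ are $\chi$
distinct elements of ${}^\kappa\kappa$. Counting names gives
$2^{\kappa^+}\le\chi$.
\end{proof}

The last claim of this section will be used against theories with SOP$_1$.

\begin{Claim}\label{triangle}
Let $\bt$ be a small template with $\kappa^{++}\subseteq Y$ and all
$S_\alpha$ unbounded. In the extension by $P$ there are
$t^\alpha_y\in{}^y2$ ($\alpha<\kappa^{++}$, $y<\kappa^+$) with the following
property. For any functions $z_\alpha:\kappa^+\to\kappa^+$ and
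$s_\alpha:\kappa^+\to V_\kappa$ ($\alpha<\kappa^{++}$) there are
$y_0<y_1<y_2$ and $\alpha_{01},\alpha_{12},\alpha_{02}$ such that
\begin{description}
\item{(a)} for these three $\alpha$ and for $k<3$, the value $z_\alpha(y_k)$
depends only on $k$, and $s_\alpha(y_k)$ is constant,
\item{(b)} $t^{\alpha_{kl}}_{y_k}\cat d_{kl}\subseteq t^{\alpha_{kl}}_{y_l}$
for $k<l$, where $d_{01}=d_{12}=0$ and $d_{02}=1$.
\end{description}
\end{Claim}

\begin{proof}
For $y>0$ fix a map from $\kappa$ onto $y\times2$ taking each value $\kappa$
times. For $\nu<\kappa$, apply it to the second component of the generic
vertex in the $(\kappa\cdot y+\nu)$-th slot of $\alpha$. Call the result the
$\nu$-th entry of the {\em $(\alpha,y)$-list}. By \ref{glue}(2), an entry
whose slot is empty can be given any value.

Define $t^\alpha_y$ by recursion on $y$. Go through the list, and at an entry
$(x,d)$ accept $t^\alpha_x\cat d$ if it is comparable with all sequences
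accepted earlier. Pad the union of the accepted sequences with zeros to
length $y$. Then:
\begin{description}
\item{$(**)$} if $0<x<y$, the lists of $x$ and $y$ agree below $\nu$, and the
$\nu$-th entry for $y$ is $(x,d)$, then
$t^\alpha_x\cat d\subseteq t^\alpha_y$.
\end{description}

Work in the ground model, above a given condition, with names for the
functions. For each $\alpha$ and each $y$ of cofinality $\kappa$, choose a
condition $p^\alpha_y$ which has $\alpha$ as a coordinate and decides
$z_\alpha(y)$ and $s_\alpha(y)$. Extending it $\omega$ times, arrange that it
fills exactly an initial segment of the $(\alpha,y)$-list.

Fix $\alpha$. By Fodor's lemma, that segment and the value of $s_\alpha(y)$
are constant for $\kappa^+$ many $y$. Thin out so that the vertex sets and
the coordinate sets form $\Delta$-systems, and the restrictions to the roots
are equal. We may also assume that non-root vertices of different conditions
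have different levels. Finally we may assume that these levels lie above
those of the root, and above $S_\beta\cap S_{\beta'}$ for all distinct root
coordinates $\beta,\beta'$. The union of any two of the conditions is now a
precondition above both. Select $y_0<y_1<y_2$, with $y_l$ above the levels of
$p^\alpha_{y_k}$ for $k<l$, and write $p^\alpha_k$ for $p^\alpha_{y_k}$.

Now vary $\alpha$, using $(\kappa^+)^{<\kappa}=\kappa^+$. For $\kappa^{++}$
many $\alpha$, the sets $\bigcup_kw^{p^\alpha_k}$ form a $\Delta$-system with
a root $w^*$ not containing $\alpha$. We may assume that the $y_k$, the
decided values and the preconditions $p^\alpha_k|(w^*,\kappa^+)$ do not
depend on $\alpha$. Take three distinct such indices
$\alpha_{kl}=\alpha_{lk}$, and let $q_k=\bigcup_{l\ne k}p^{\alpha_{kl}}_k$.
The two conditions in this union have the same labelled vertex set and agree
on their common coordinates. So $q_k$ is a condition above both.

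A coordinate common to $q_k$ and $q_l$ occurs, with the same functions, in
$p^{\alpha_{kl}}_k$ and $p^{\alpha_{kl}}_l$. The three vertex sets form a
$\Delta$-system. Hence $q_0\cup q_1\cup q_2$ is a precondition above each
$q_k$, and so a draft by \ref{glue}(4). For $k<l$, give the first empty entry
of the $(\alpha_{kl},y_l)$-list the value $(y_k,d_{kl})$, and extend to a
condition. This condition forces (a), and by $(**)$ it forces (b).
\end{proof}

\section{From a measurable to a singular cardinal}\label{sing}

\begin{Hypothesis}\label{hyp}
GCH holds, $2\le n<\omega$ and $\chi=\kappa^{+n}$. There is an elementary
embedding $j:V\to M$ with critical point $\kappa$, such that
${}^\kappa M\subseteq M$ and $(\kappa^{+n})^M=\chi$.
\end{Hypothesis}

Under GCH this holds if $\kappa$ is $(\kappa+n)$-strong. For $n=2$ it can be
forced from $o(\kappa)=\kappa^{++}$, by Gitik \cite{Gi89}. Passing to the
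derived extender, we may assume that every element of $M$ is $j(F)(\gamma)$
with $\Dom(F)=\kappa$ and $\gamma<\chi$. We use the standard facts about
lifting embeddings from \cite{Cu10}.

\begin{MainClaim}\label{lift}
Under Hypothesis \ref{hyp} there are generic extensions
$V\subseteq V'\subseteq V_1$, preserving the cardinals $\ge\kappa$, such that:
\begin{description}
\item{(1)} $V'\models2^\kappa=\kappa^+$, and $V_1$ is an extension of $V'$ by
$P(\bt)$, for a small template $\bt$ with $Y=\chi$ and all $S_\alpha$
unbounded.
\item{(2)} $V_1$ satisfies $\Un(\kappa)$ and $2^\kappa=2^{\kappa^+}=\chi$.
\item{(3)} In $V_1$ the embedding $j$ lifts to the ultrapower
$j:V_1\to M_1$ by a normal measure $U$, and there is an $M_1$-generic filter
$\Gamma$ on $\Coll(\kappa^{+n+1},<j(\kappa))^{M_1}$.
\end{description}
\end{MainClaim}

\begin{proof}
Let ${\mathbb R}$ be the Easton support iteration of length $\kappa$ which,
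at each Mahlo $\nu$, forces with $\Add(\nu^+,\nu^{+n})$ and then with the
forcing of Main Claim \ref{exist} for $\nu$. In $M$,
\[
j({\mathbb R})={\mathbb R}*\Add(\kappa^+,\chi)*P*{\mathbb R}'.
\]
Let $G*G_0*g$ be generic over $V$ for the first three factors. Put
$V'=V[G][G_0]$, $M'=M[G][G_0]$ and $V_1=V'[g]$. Here $P=P(\bt)$, where $\bt$,
$\KK$ and the objects of \ref{exist}(3) are constructed in $M'$.

The model $M'$ is closed under $\kappa$-sequences in $V'$. So $\bt$ is a
small template in $V'$, with the same conditions, and $P$ is $\kappa^+$-cc
there. Hence $M'[g]$ is closed under $\kappa$-sequences in $V_1$. Item (1)
and the cardinal arithmetic follow.

\medskip
\underline{Universality in $V_1$.} We know that $\Un(\kappa)$ holds in
$M'[g]$. Let $\ell\in V_1$ be a labelling of $\kappa^+$. All restrictions
$\ell\rest(y+1)$ lie in $\HH(\kappa^+)$, which belongs to $M'[g]$ and has
size $\kappa^{+n}$ there. The two models agree on $\kappa^{+k}$ for
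$k\le n$. By induction on $k$, every subset of $\kappa^{+k}$ of size
$\kappa^+$ is therefore covered by a set in $M'[g]$ of size $\kappa^+$ there.

So the restrictions lie in a set ${\cal T}\in M'[g]$ of $\kappa^+$ labellings
of successor ordinals $<\kappa^+$, closed under restriction to successor
ordinals. In $M'[g]$, well-order ${\cal T}$ in type $\kappa^+$, extending
inclusion. For $t\subseteq t'$ with last points $x\le y$, label $(t,t')$ by
$t'(x,y)$, with each entry $z$ replaced by $t'\rest(z+1)$. Label the other
pairs trivially. Then $y\mapsto\ell\rest(y+1)$ embeds $\ell$ into this
labelling, which embeds into the universal one of $M'[g]$. This proves (2).

\medskip
\underline{Lifting to $V'$.} In $M'[g]$ the forcing ${\mathbb R}'$ is
$(<\chi^+)$-closed. Its maximal antichains have names $j(F)(\gamma)$ with
$F:\kappa\to V_\kappa$. They thus fall into $\kappa^+$ families, each lying
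in $M'[g]$ and of size $\le\chi$ there. Meeting one family at a time, we
build a generic filter in $V_1$ and lift $j$ to $V[G]$. By distributivity,
$j[G_0]$ generates a generic filter.

We obtain $j:V'\to M^*$, where $M^*\supseteq M'[g]$ is closed under
$\kappa$-sequences in $V_1$. In particular, the restriction of $j$ to any
subset of $M'$ of size $\kappa$ is in $M^*$. Every element of $M^*$ is
$j(F)(\gamma)$ with $F\in V'$, $\Dom(F)=\kappa$ and $\gamma<\chi$.

\medskip
\underline{Renaming the coordinates.} We want a master condition which uses
all the coordinates in $j[\chi]$. To have it in $M^*$, we rename them. In
$M'$, enumerate the types in length $\kappa^+$, and well-order $\KK$ first by
the index of the type. Let $\KK_\xi$ be the initial segment of sets whose
type has index $<\xi$. Each $\eta<j(\chi)$ lies in $j(X)$ for some
$X\in\KK$. For the first such $X$ put
\[
\pi(\eta)=(X,\,j(e_X)^{-1}(\eta)).
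\]
The map $\pi$ is injective. We claim that
\begin{equation}\label{amen}
\langle\pi\circ j(e_X):X\in\KK_\xi\rangle\in M^*
\quad\mbox{for all }\xi<\kappa^+.
\end{equation}
The partial map $E_{X,X'}=e_{X'}^{-1}\circ e_X$ is the order isomorphism from
$e_X^{-1}[X']$ to $e_{X'}^{-1}[X]$. For $X,X'\in\KK_\xi$ there are at most
$\kappa$ such maps, so $\langle j(E_{X,X'}):X,X'\in\KK_\xi\rangle\in M^*$.
Now $\pi(j(e_X)(\gamma))=(X',j(E_{X,X'})(\gamma))$ for the first $X'$ for
which the right side is defined. This proves (\ref{amen}).

It follows that $\pi\rest j(X)\in M^*$ for $X\in\KK$. The singletons all have
one type, so also $\langle\pi(j(\alpha)):\alpha<\chi\rangle\in M^*$. We let
$\pi$ act on preconditions and templates by renaming coordinates.

For $\xi<\kappa^+$ let $\bw_\xi$ be the union of the $\pi(j(\bt_s))$ over the
slots $s$ of level $<\xi$, with all $\pi(j(\alpha))$ added as coordinates.
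Now $\pi(j(\bt_s))$ is $j(\bar\bt_s)$ renamed by $\pi\circ j(e_{X_s})$, and
at most $\kappa$ shapes occur. So $\bw_\xi\in M^*$ by (\ref{amen}).

Each slot of $\bw_\xi$ has, up to renaming, the same rules, the same box and
the same conditions in that box as it has in $j(\bt)$. Hence in $M^*$,
$\bw_\xi$ is a template for the cardinal $j(\kappa)$. Its slots have level
$<j(\xi)$, and it is a subtemplate of $\bw_{\xi'}$ for $\xi'>\xi$.

Let $m_\xi=\bigcup\{\pi(j(p|\xi)):p\in g\}$. It is computed from $g$,
$j\rest\xi$ and $\pi\circ j\rest\chi$, so it belongs to $M^*$. As a directed
union of $\chi<j(\kappa)$ conditions, it is a condition of $\bw_\xi$. Also
$m_{\xi'}|j(\xi)=m_\xi$ for $\xi<\xi'$.

\medskip
\underline{Lifting to $V_1$.} In $V_1$ we choose conditions $p_\xi\in M^*$ of
$\bw_\xi$, with levels $<j(\xi)$, such that
\begin{equation}\label{chain}
m_\xi\le p_\xi,\qquad p_\zeta\le p_\xi|j(\zeta)\quad\mbox{for }\zeta<\xi.
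\end{equation}
Let $p_0=m_0$. Given $p_\xi$, the union $m_{\xi+1}\cup p_\xi$ is a draft
above $m_{\xi+1}$, by \ref{glue}(3). For every $\alpha<\chi$, fill the first
$\chi$ slots that $\pi(j(\alpha))$ has in $\bw_{\xi+1}$, or all of them if
there are fewer. Apply Claim \ref{complete} in $M^*$ to get $p_{\xi+1}$.

At a limit $\xi$ take the union, which is in $M^*$ by closure. For
$\zeta<\xi$, its restriction to $j(\zeta)$ is the union of the increasing
chain $\langle p_{\zeta'}|j(\zeta):\zeta\le\zeta'<\xi\rangle$. So by
(\ref{loc}) it is a condition. It satisfies (\ref{chain}), since a failure of
$m_\xi\le p_\xi$ would appear below some $j(\zeta)$.

Let $g^*$ be the set of $r\in j(P)$ such that $\pi(r)\le p_\xi$ for all large
$\xi$. It is closed under weakening and includes $j[g]$. Any
$r,r'\in g^*$ lie in $j(P_B)$ for some box $B=(Z,\delta)$ of size
$\le\kappa$. For large $\xi$, the precondition
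$\pi^{-1}(p_\xi|(\pi[j(Z)],j(\delta)))$ is in $M^*$, and it is a condition of
$j(P)$ above $r$ and $r'$. So the members of $g^*$ are pairwise compatible.

Let $A=j(F)(\gamma)$ be a maximal antichain of $j(P)$. We may assume that
each $F(\nu)$ is a maximal antichain of $P$. Then $F\in M'$. Take $\alpha$
for $F$ as in \ref{exist}(2). For large successor $\xi$, the condition
$p_\xi$ fills the $\gamma$-th slot of $\pi(j(\alpha))$. By (D1) for the
diagonal pair at that vertex, $\pi(r)\le p_\xi$ for some $r\in A$. By
(\ref{chain}) and (\ref{loc}) this persists at later stages, so $r\in g^*$.

Thus $g^*$ is generic over $M^*$, and $j$ lifts to
$j:V_1\to M_1=M^*[g^*]$.

The hull $\{j(F)(\kappa):F\in V_1\}$ contains every subset of $\kappa$, and a
map of ${\cal P}(\kappa)$ onto $\chi$. So it includes $\chi$, and equals
$M_1$. Hence $j$ is a normal ultrapower. Finally, the maximal antichains of
the collapse in (3) have the form $j(F)(\gamma)$ with $F\in V[G]$ and
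$F:\kappa\to V_\kappa^{V[G]}$. So $\Gamma$ is built just as the generic for
${\mathbb R}'$ was.
\end{proof}

To make $\kappa$ singular we use one of three forcings $\QQ$. The first is
Prikry forcing. The second is Magidor forcing for a coherent sequence of
regular uncountable length $\theta<\kappa$, with all points above $\theta$.
The third is Prikry forcing for $U$ with the collapses
$\Coll(\kappa_i^{+n+1},<\kappa_{i+1})$ interleaved and guided by $\Gamma$.
Here $\kappa_0=\omega$, and the Prikry points $\kappa_1,\kappa_2,\dots$ are
taken to be Mahlo. In the first and third cases let $\theta=\omega$. We need
the following standard properties; see \cite{Gi10}, \cite{Cu92} and
\cite[\S3]{CDM}.

\begin{Fact}\label{Q}
A condition in $\QQ$ is a pair $(s,C)$. The {\em stem} $s\in V_\kappa$ lists
finitely many points, and the {\em constraint} $C$ restricts the generic
object beyond the stem. The generic points form a club of $\kappa$ and are
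inaccessible in the ground model. The forcing is $\kappa^+$-cc, has size
$2^\kappa$, and makes $\kappa$ a strong limit of cofinality $\theta$. In the
third case $\kappa$ becomes $\aleph_\omega$. Moreover:
\begin{description}
\item{(1)} Finitely many conditions with the same stem have a common
extension with that stem.
\item{(2)} Given constraints $C_\iota$ ($\iota<\kappa$), there is one which,
for each $\iota$, implies $C_\iota$ at all points above $\iota$.
\item{(3)} The stems with last point $\nu$ (where $\nu=0$ if there is none)
form a $\kappa$-cc poset ${\mathbb L}_\nu$. For each sentence, the stems $s$
for which some $(s,C)$ decides it are dense in ${\mathbb L}_\nu$.
\item{(4)} Let $H$ be generic, let $\nu$ be $0$ or a generic point, and let
$\nu'$ be the next point. Every maximal antichain of ${\mathbb L}_\nu$ that
lies in $V_{\nu'}$ contains the stem of a member of $H$. For any stem $s$ of
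a member of $H$, we have $(s,C)\in H$ iff the generic object beyond $s$ obeys
$C$.
\end{description}
\end{Fact}

\begin{Observation}\label{cover}
In the extension by $\QQ$, let $F$ map an ordinal $<\kappa$ into the
ordinals. Then $F$ is covered by an increasing union of $\theta$ ground model
sets, each of size $<\kappa$. If $|F|<\theta$, one of these sets covers $F$.
\end{Observation}

\begin{proof}
For $\gamma<\kappa$ take the set of pairs forced into $F$ by some condition
with stem in $V_\gamma$. By \ref{Q}(1) it has size $<\kappa$. Let $\gamma$
run through a cofinal $\theta$-sequence.
\end{proof}

\begin{Definition}
A complete Boolean algebra $\BB$ is {\em narrow} (at $\kappa$) if it is
$\kappa^+$-cc and has a subset $\BB_0$ of size $\le\kappa$ as follows. Say
that $q$ {\em reduces} $b\in\BB$ if $q\wedge b=q\wedge b_0$ for some
$b_0\in\BB_0$. Then for any $\kappa$ elements of $\BB$, densely many $q$
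reduce all of them.
\end{Definition}

\begin{Claim}\label{narrow}
The completion of $\QQ$ is narrow.
\end{Claim}

\begin{proof}
For $\gamma<\kappa$ and $x\in V_\kappa$ consider the statement: some member
of $H$ has its stem in $x\cap{\mathbb L}_\nu$, where $\nu$ is the supremum of
the generic points below $\gamma$. Let $\BB_0$ consist of the Boolean values
of these statements.

Suppose that we are given $(s,C)$ and $\kappa$ many $b\in\BB$. For each such
$b$ and each $\nu$, choose a maximal antichain $A_{b,\nu}$ of
${\mathbb L}_\nu$, and constraints $C_{b,t}$ for $t\in A_{b,\nu}$, such that
$(t,C_{b,t})$ decides $b$. Index all the $C_{b,t}$ by ordinals $<\kappa$, and
strengthen $C$ as in \ref{Q}(2). We show that $(s,C)$ now reduces each $b$.

Take $\gamma<\kappa$ of cofinality $\omega$, with $s\in V_\gamma$, such that
for every $\nu<\gamma$ we have $A_{b,\nu}\in V_\gamma$ and the $C_{b,t}$
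($t\in A_{b,\nu}$) have indices $<\gamma$. Let $x$ be the set of those
$t\in\bigcup_{\nu<\gamma}A_{b,\nu}$ for which the decision is positive.

If $(s,C)\in H$, then $\nu<\gamma<\nu'$ for some $\nu,\nu'$ as in
\ref{Q}(4). Some $t\in A_{b,\nu}$ is the stem of a member of $H$. For every
such $t$ we have $(t,C_{b,t})\in H$, because all later points exceed $\gamma$
and obey $C$. So $b$ holds iff the statement for $\gamma,x$ holds.
\end{proof}

\begin{Definition}
A {\em $(\theta,\sigma)$-diagram} on a set $A$ of ordinals is a pair $(u,c)$,
where $u(y)\in[A\cap y]^{<\theta}$ for $y\in A$, and $c$ colours the nonempty
finite subsets of $A$ by ordinals $<\sigma$. A {\em copy} of a diagram is its
image under an order isomorphism. A family of diagrams, which we denote by
their domains, is {\em coherent} if
\begin{description}
\item{(i)} any two members $A,A'$ have the same $u$ and the same $c$ on
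$A\cap A'$,
\item{(ii)} for each member $A$ and $d\in A$, the sets $A\cap A'\cap d$, for
members $A'$ containing $d$, form a chain under inclusion.
\end{description}
\end{Definition}

\begin{CrucialClaim}\label{coherent}
Let $\kappa$ be inaccessible with $\Un(\kappa)$, let $\BB$ be narrow, and let
$\theta,\sigma<\kappa$. Suppose that in the extension by $\BB$ every set of
$<\theta$ ordinals is covered by a ground model set of size $<\kappa$. Then
in the extension some coherent family of diagrams on subsets of $\kappa^+$
contains a copy of every $(\theta,\sigma)$-diagram on $\kappa^+$.
\end{CrucialClaim}

\begin{proof}
Fix a universal labelling $\ell^*$. A {\em table} is a function from an
element of $V_\kappa$ to $\BB_0$. Fix a coding of tables by ordinals
$<\kappa$.

Let $(\dot u,\dot c)$ name a diagram on $\kappa^+$. We choose maximal
antichains $Q_y\subseteq\BB$ by recursion on $y<\kappa^+$. A {\em node over}
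$y$ is a pair $(y,q)$ with $q\in Q_y$. It is {\em live} if $q$ is in the
generic filter. At stage $y$ list the nodes over smaller ordinals, without
repetition and in length $\le\kappa$, as $a^y_0,a^y_1,\dots$. Let $a^y_\nu$
lie over $x_\nu$. Choose $Q_y$ so that each $q\in Q_y$ reduces the Boolean
values of all the statements
\begin{equation}\label{stat}
a^y_\nu\mbox{ is live},\qquad x_\nu\in\dot u(y),\qquad
\dot c(\{x_\nu:\nu\in F\}\cup\{y\})=\iota,
\end{equation}
where $F$ is finite, possibly empty, and $\iota<\sigma$. By the covering
assumption we may also require that, for some $\nu_q<\kappa$, the condition
$q$ forces all live nodes over members of $\dot u(y)$ to have index $<\nu_q$.

For $b=(y,q)$ let $L(b,\rho)$ be the following label. Its sequence is
$\langle a^y_\nu:\nu<\rho\rangle$. Its table gives, for each statement in
(\ref{stat}) with indices $<\rho$, a member of $\BB_0$ to which $q$ reduces
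it. The table is indexed by the kind of statement and by $\nu$ or
$(F,\iota)$. Order the nodes in type $\kappa^+$, first by $y$. Label $(b,b)$
by $L(b,\nu_q)$, label $(a^y_\nu,b)$ by $L(b,\nu+1)$, and label the other
pairs trivially. In the ground model, embed this labelling into $\ell^*$ by
some $f$.

In the extension there is exactly one live node over each $y$. Let $A$ be the
image of the live nodes under $f$, and copy the diagram onto $A$. We claim
that the copies obtained from all names form a coherent family.

Let $d=f(y,q)\in A$. The label $\ell^*(d,d)$ and the generic filter determine
$u(d)$ and $c(\{d\})$, by a procedure which does not depend on the name or on
$f$. Well-order $A\cap d$ by the index $\nu$ of $f(a^y_\nu)$, and call this
order $\prec$. For $a\in A\cap d$, the label $\ell^*(a,d)$ and the generic
filter similarly determine the set $\{a'\in A\cap d:a'\preceq a\}$, and the
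colour of $F\cup\{d\}$ for each of its finite subsets $F$.

Hence if $a,d\in A\cap A'$, then this set is included in $A'$ as well, with
the same colours. So $A\cap A'\cap d$ is an initial segment of $\prec$, and
both (i) and (ii) follow.
\end{proof}

\section{Universal models}\label{models}

\begin{Theorem}\label{main}
\begin{description}
\item{(1)} Assume GCH. Let $\kappa$ be supercompact, and let $\theta<\kappa$
and $\chi>\kappa^+$ be regular. Then in a generic extension preserving the
cardinals $\ge\kappa$, the cardinal $\kappa$ is a strong limit of cofinality
$\theta$, we have $2^\kappa=2^{\kappa^+}=\chi$, and a theory $T$ of size
$<\kappa$ has a universal model in $\kappa^+$ iff $T$ is simple and
$\kappa(T)\le\theta$.
\item{(2)} Assume Hypothesis \ref{hyp}. Then in a generic extension
$\aleph_\omega$ is a strong limit,
$2^{\aleph_\omega}=2^{\aleph_{\omega+1}}=\aleph_{\omega+n}$, and a theory of
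size $<\aleph_\omega$ has a universal model in $\aleph_{\omega+1}$ iff it is
supersimple.
\end{description}
\end{Theorem}

\noindent{\bf Proof.}
For (1), obtain $V'$ by Laver's preparation \cite{Laver}, started above
$\theta$, followed by $\Add(\kappa^+,\chi)$. Obtain $V_1$ by forcing with the
$P$ of Main Claim \ref{exist}. Both steps after the preparation are
$(<\kappa)$-directed-closed, so $\kappa$ is supercompact in $V_1$. Let $\QQ$
be Prikry or Magidor forcing. For (2), take $V'$ and $V_1$ from Main Claim
\ref{lift}, and let $\QQ$ be the forcing with interleaved collapses.

In both cases let $W$ be the extension of $V_1$ by $\QQ$. The cardinal
arithmetic of $W$ is as stated. In particular $\kappa^{<\theta}=\kappa$ and
$\kappa^\theta>\kappa^+$. We work in $W$, in a monster model of a theory $T$
of size $<\kappa$.

\begin{Fact}\label{simple}
(See \cite{HKP}, \cite{Cas}.) Let $T$ be simple. The calculus of nonforking
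extends to sequences of hyperimaginaries, and is unaffected by taking bounded
closures. Moreover:
\begin{description}
\item{(1)} Suppose that $C\subseteq C_0\cap C_1$, $C_0\ind_CC_1$,
$e_0\equiv_{\bdd(C)}e_1$ and $e_k\ind_CC_k$ for $k<2$. Then there is
$e\ind_CC_0C_1$ with $e\equiv_{\bdd(C_k)}e_k$ for $k<2$.
\item{(2)} For a set $C$ of real elements, $\bdd(C)$ is interdefinable with
the union of the $\bdd(F)$ for finite $F\subseteq C$. (This follows by
compactness, since equality of Lascar strong types means Lascar distance
$\le2$.) Each such $\bdd(F)$ is interdefinable with a sequence of at most
$2^{|T|}$ countable hyperimaginaries.
\end{description}
\end{Fact}

\begin{Claim}\label{amalgam}
Let $T$ be simple with $\kappa(T)\le\theta$, and let
$\sigma=2^{2^{|T|}}\le\lambda$. Suppose that a coherent family of diagrams on
subsets of $\lambda$ contains a copy of every $(\theta,\sigma)$-diagram on
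$\lambda$. Then $T$ has a universal model in $\lambda$.
\end{Claim}

\begin{proof}
By joint embedding we may name a model of size $|T|$ by constants, so that
$\bdd(\emptyset)$ is definable. Given a model $\{a_y:y<\lambda\}$, choose
$u(y)\in[y]^{<\theta}$ with $a_y\ind_{a_{u(y)}}a_{<y}$. For finite nonempty
$F$ choose a sequence $\bar a_F$ for $\bdd(a_F)$ as in \ref{simple}(2),
beginning with $a_{\max F}$. Write $a[Z]$ for the sequence of all $\bar a_F$
with $F\subseteq Z$. It is interdefinable with $\bdd(a_Z)$. Let $c(F)$ code
the sorts and the type of $a[F]$, indexed through the increasing enumeration
of $F$. We use one coding for all models.

Let ${\cal A}$ consist of the members of the coherent family which are copies
of such diagrams, and let $I=\bigcup{\cal A}$. For each $A\in{\cal A}$ fix a
corresponding system $a^A[A]$. By coherence, $u$ is well defined on $I$, and
$a^A[A\cap A']\equiv a^{A'}[A\cap A']$.

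By recursion on $d\in I$ we choose $\bar b_F$ for all finite $F$ with maximum
$d$ that lie in a member of ${\cal A}$. Writing $b_d$ for the first term of
$\bar b_{\{d\}}$, we require
\begin{description}
\item{(a)} $b[A\cap(d+1)]\equiv a^A[A\cap(d+1)]$ whenever $d\in A\in{\cal A}$,
\item{(b)} $b_d\ind_{b_{u(d)}}b_{I\cap d}$.
\end{description}
By (a), any model of size $\lambda$ containing all the $b_d$ will be
universal.

Suppose that we have reached $d$. If $Z_0,Z_1\subseteq I\cap d$ are closed
under $u$, then
\begin{equation}\label{indep}
b_{Z_0}\ind_{b_{Z_0\cap Z_1}}b_{Z_1}.
\end{equation}
To see this, prove it for $Z_0\cap e$ and $Z_1\cap e$ by induction on $e$.
Limits follow from finite character. If $e$ lies in just one $Z_k$, then by
(b), $b_e$ is independent from all earlier elements over $b_{Z_k\cap e}$, and
transitivity applies. If $e$ lies in both, then $b_e$ is independent from all
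earlier elements over $b_{Z_0\cap Z_1\cap e}$, so it can be added to the base.

For $A\ni d$ write $A^-=A\cap d$. By (a) at the earlier stages,
$b[A^-]\equiv a^A[A^-]$. Use this to transfer the type of
$\langle\bar a^A_F:\max F=d\rangle$ over $a^A[A^-]$ to a type $p_A$ over
$b[A^-]$, in variables $\bar x_F$. Let $x[Z]$ denote the variables
$\bar x_{F\cup\{d\}}$ for finite $F\subseteq Z$. The types $p_A$ and $p_{A'}$
agree on $x[A^-\cap A'^-]$ over $b[A^-\cap A'^-]$.

We show that for every finite nonempty set ${\cal B}$ of such $A$, the union
$\bigcup_{A\in{\cal B}}p_A$ has a realisation in which $x_d$ is independent
over $b_{u(d)}$ from $\bigcup_{A\in{\cal B}}b_{A^-}$. By extension and
compactness, this gives (a) and (b) at $d$.

We use induction on $|{\cal B}|$. The case $|{\cal B}|=1$ holds by the choice
of $u$. Otherwise let $Z=\bigcap_{A\in{\cal B}}A^-$, which includes $u(d)$.
Put $A\sim A'$ if $A=A'$ or $A^-\cap A'^-\ne Z$. By the chain condition in
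the definition of coherence, $\sim$ is an equivalence relation. It has at
least two classes, since for fixed $A$ the least of the sets $A^-\cap A'^-$
($A'\ne A$) is $Z$. Split ${\cal B}$ into two nonempty unions of classes
${\cal B}_0,{\cal B}_1$, and put $Z_k=\bigcup_{A\in{\cal B}_k}A^-$. Then
$Z_0\cap Z_1=Z$, and the two halves share exactly the variables $x[Z]$.

Realise each half by induction, and let $e_k$ be the value of $x[Z]$ in the
$k$-th realisation. Then $e_0\equiv_{\bdd(b_Z)}e_1$. Also
$e_k\ind_{b_Z}b_{Z_k}$, since $x[Z]$ is bounded over $x_db_Z$. By
(\ref{indep}) and \ref{simple}(1) there is $e\ind_{b_Z}b_{Z_0\cup Z_1}$ with
$e\equiv_{\bdd(b_{Z_k})}e_k$ for $k<2$. Move the $k$-th realisation by an
automorphism over $\bdd(b_{Z_k})$ which takes $e_k$ to $e$. The two
realisations now agree on their common variables. The required independence
of $x_d$ follows by transitivity.
\end{proof}

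We turn to non-existence, for which we need the following.

\begin{Fact}\label{trees}
(See \cite{Shc}, \cite{Cas}, \cite{CR} for (1) and (2), and \cite{KR1},
\cite{KR2} for (3).)
\begin{description}
\item{(1)} If $T$ is simple and $\kappa(T)\le\theta$ fails, then there are
formulas $\varphi_i$, integers $k_i$ ($i<\theta$) and finite tuples $a_\eta$
($\eta\in{}^{<\theta}\kappa^+$) as follows. For $\eta$ of length $\theta$,
the set $\{\varphi_i(x,a_{\eta\rest(i+1)}):i<\theta\}$ is consistent. For
$\eta$ of length $i$, the set
$\{\varphi_i(x,a_{\eta\cat\zeta}):\zeta<\kappa^+\}$ is $k_i$-inconsistent.
\item{(2)} A theory which is not simple has TP$_2$ or SOP$_1$. Here TP$_2$
means that there is an infinite array of instances of a formula, with
$2$-inconsistent rows, in which every choice of one instance from each row is
consistent. SOP$_1$ means that there are instances $\varphi(x,a_t)$
($t\in{}^{<\omega}2$), consistent along branches, such that
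$\varphi(x,a_{t\cat1})\wedge\varphi(x,a_{t'})$ is inconsistent whenever
$t\cat0\subseteq t'$.
\item{(3)} Let $T$ be NSOP$_1$ and $M$ a model. A formula $\varphi(x,a)$
Kim-forks over $M$ iff it is inconsistent along some, equivalently every,
Morley sequence of a global $M$-invariant extension of $\tp(a/M)$.
Kim-independence $\ind^K_M$ is symmetric. If
$\langle z^m:m<\omega\rangle$ is $M$-indiscernible, $z^m\ind^K_Mz^{<m}$ for
all $m$, and $\varphi(x,z^0)$ Kim-forks over $M$, then
$\{\varphi(x,z^m):m<\omega\}$ is inconsistent.
\end{description}
\end{Fact}

In the next two claims fix $N\models T$, enumerated in type $\kappa^+$, and
let $N_\xi$ be the set of its first $\xi$ elements. Let ${\cal D}$ be the
family of subsets of $\kappa^+$ of order type $\kappa$ which belong to $V'$.
As $V'\models2^\kappa=\kappa^+$, it has size $\kappa^+$. Since $W$ is a
$\kappa^+$-cc extension of $V'$, every club of $\kappa^+$ includes a member
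of ${\cal D}$. For $\xi\in D\in{\cal D}$, let $\xi'$ be the next element of
$D$. We use two remarks.
\begin{description}
\item{(A)} Given $D\in{\cal D}$ and $\kappa^+$ sets of size $<\kappa$, some
increasing $\theta$-sequence of successor points of $D$ is contained in none
of these sets. Indeed, there are $\kappa^\theta>\kappa^+$ such sequences, and
each set contains fewer than $\kappa$ of them.
\item{(B)} Take a continuous increasing chain of elementary submodels of
$\HH(\Theta)$ of size $\kappa$, which include $\kappa$ and contain the
enumerated $N$ and some given parameters. Index it as
$\langle X_\xi:\xi\in E\rangle$, where $X_\xi\cap\kappa^+=\xi$ and $E$ is a
club. Let $\xi\in D\subseteq E$, and let
$\langle z_\zeta:\zeta<\kappa^+\rangle\in X_\xi$ be a sequence of finite
tuples from $N$. By elementarity $z_\xi\subseteq N_{\xi'}$, and each formula
in $\tp(z_\xi/N_\xi)$ is satisfied by $z_\zeta$ for unboundedly many $\zeta$.
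\end{description}

\begin{Claim}\label{long}
If $T$ is simple and $\kappa(T)\le\theta$ fails, then $N$ is not universal.
\end{Claim}

\begin{proof}
For a finite tuple $y$ from $N$, let $L(y,D)$ be the set of $\xi\in D$ such
that $\tp(y/N_{\xi'})$ divides over $N_\xi$. By local character it has size
$\le|T|$. By (A) choose $\eta_D$ contained in no $L(y,D)$. Take the tree of
\ref{trees}(1), which has $\kappa^+$ nodes. Let $N^*$ be a model of size
$\kappa^+$ containing the tree and, for each $D$, a realisation $b_D$ of the
branch $\eta_D$.

Suppose that $f:N^*\to N$ is elementary. Apply (B) with $f$ and the tree as
parameters, and take $D\subseteq E$. Let $i<\theta$ and $\xi=\eta_D(i)$. The
sequence $\eta_D\rest i$ is bounded in $\xi$, and $\kappa^{<\theta}=\kappa$,
so it belongs to $X_\xi$. Put $z_\zeta=f(a_{(\eta_D\rest i)\cat\zeta})$.

By (B) and compactness there is an infinite sequence of realisations of
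$\tp(z_\xi/N_\xi)$ along which $\varphi_i$ is $k_i$-inconsistent. So
$\varphi_i(x,z_\xi)$ divides over $N_\xi$, and $\xi\in L(f(b_D),D)$. This
holds for every $i$, contrary to the choice of $\eta_D$.
\end{proof}

\begin{Claim}\label{tp2}
If $T$ is NSOP$_1$ and has TP$_2$, then $N$ is not universal.
\end{Claim}

\begin{proof}
Take an array $\varphi(x,a_{i,\zeta})$ witnessing TP$_2$, with rows
$i<\theta^+$ and columns ordered as $\kappa^++\omega^*$, in which each row is
indiscernible in a Skolemisation. Let $M_i$ be the Skolem hull of the
$\omega^*$-part of row $i$, and return to the original language. Every
increasing $\omega$-sequence from the $\kappa^+$-part of the row is a Morley
sequence over $M_i$ of one global type finitely satisfiable in $M_i$, namely
an ultrafilter average of the $\omega^*$-part. Let $J_i$ be one such
sequence.

We first find a finite tuple $c_i$ from $M_i$ for which there are no $y$ and
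$z^m,J^m$ ($m<\omega$) satisfying
\begin{equation}\label{bad}
\varphi(y,z^m),\qquad J^m\equiv_{c_i}J_i,\qquad
\mbox{all terms of }J^m\mbox{ realise }\tp(z^m/c_iz^{<m}).
\end{equation}
If there were no such tuple, compactness would give a solution with $M_i$ in
place of $c_i$. The conditions pass to subsequences, so by Ramsey's theorem
and compactness we may take $\langle z^m\rangle$ to be $M_i$-indiscernible.
By \ref{trees}(3), the sequence $J^m$ shows that $z^{<m}\ind^K_{M_i}z^m$, and
so $z^m\ind^K_{M_i}z^{<m}$. The sequence $J^0$ shows that $\varphi(x,z^0)$
Kim-forks over $M_i$. This contradicts the last part of \ref{trees}(3).

For finite tuples $y,c$ from $N$, let $L(y,i,c,D)$ be the set of $\xi\in D$
with $c\subseteq N_\xi$ for which there are $z\subseteq N_{\xi'}$ and a
sequence $J$ of realisations of $\tp(z/N_\xi)$, in the monster model, such
that $\varphi(y,z)$ and $Jc\equiv J_ic_i$. This set is finite. Otherwise, on
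moving $c$ to $c_i$, we would get a solution of (\ref{bad}).

Code finite tuples from $N$ by ordinals $<\kappa^+$. Let ${\cal E}$ be the
set of partial functions $e$ from $\theta^+$ to such tuples which have a
domain of order type $\theta$ and are covered by a set in $V_1$ of size
$<\kappa$. Then $|{\cal E}|\le\kappa^+$, because
$(\kappa^+)^{<\kappa}=\kappa^+$ in $V_1$ and $\kappa$ is a strong limit in
$W$. For $D\in{\cal D}$ and $e\in{\cal E}$, use (A) to choose
$\eta_{D,e}:\Dom(e)\to D$ whose range lies in none of the sets
\[
\bigcup_{i\in\Dom(e)}L(y,i,e(i),D)\qquad(y\mbox{ from }N).
\]
Let $b_{D,e}$ realise $\{\varphi(x,a_{i,\eta_{D,e}(i)}):i\in\Dom(e)\}$. Take
a model $N^*$ of size $\kappa^+$ containing the array, the $c_i$ and all the
$b_{D,e}$.

Suppose that $f:N^*\to N$ is elementary. By Observation \ref{cover}, the
function $i\mapsto f(c_i)$ on $\theta^+$ has a restriction $e\in{\cal E}$.
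Apply (B) with $f$, the array and $e$ as parameters, and take $D\subseteq E$.
For $i\in\Dom(e)$ and $\xi=\eta_{D,e}(i)$, remark (B) and compactness show
that $z=f(a_{i,\xi})$ witnesses $\xi\in L(f(b_{D,e}),i,e(i),D)$. This
contradicts the choice of $\eta_{D,e}$.
\end{proof}

\begin{Claim}\label{sop1}
If $T$ has SOP$_1$, then it has no universal model in $\kappa^+$.
\end{Claim}

\begin{proof}
By compactness take witnesses $a_t$ to SOP$_1$ for $t\in{}^{<\kappa^+}2$, and
let $b_t$ realise $\{\varphi(x,a_{t'}):t'\subseteq t\}$. For triples
$z=(a,a',b)$ and $\hat z=(\hat a,\hat a',\hat b)$ define
\begin{align*}
R_0(z,\hat z)&\iff\varphi(\hat b,a)\wedge
\neg\exists x\,(\varphi(x,a')\wedge\varphi(x,\hat a)),\\
R_1(z,\hat z)&\iff\varphi(\hat b,a').
\end{align*}
No $z_0,z_1,z_2$ satisfy
\begin{equation}\label{tri}
R_0(z_0,z_1)\wedge R_0(z_1,z_2)\wedge R_1(z_0,z_2),
\end{equation}
since $b_2$ would realise $\varphi(x,a_0')\wedge\varphi(x,a_1)$. On the other
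hand, if $t\cat d\subseteq t'$, then $R_d$ holds between the triple
$(a_t,a_{t\cat1},b_t)$ and the corresponding triple for $t'$.

Suppose that there is a universal model, and code its triples by ordinals
$<\kappa^+$. Take the $t^\alpha_y\in V_1$ of Claim \ref{triangle}. For each
$\alpha<\kappa^{++}$, universality gives $F_\alpha:\kappa^+\to\kappa^+$ such
that $t^\alpha_x\cat d\subseteq t^\alpha_y$ implies
$R_d(F_\alpha(x),F_\alpha(y))$. Let $q\in\QQ$ force this, and force that
(\ref{tri}) has no solution.

In $V_1$ choose, for each $\alpha$ and $y$, an extension of $q$ which decides
$F_\alpha(y)$. Let $z_\alpha(y)$ be the value and $s_\alpha(y)$ the stem.
Apply Claim \ref{triangle}. The conditions chosen for the three indices and
the three $y_k$ have the same stem, so they have a common extension. It
forces a solution of (\ref{tri}), a contradiction.
\end{proof}

\centerline{\em End of the proof of Theorem \ref{main}.}
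\medskip

Suppose that $T$ is simple and $\kappa(T)\le\theta$. Since $\kappa$ is a
strong limit, $\sigma=2^{2^{|T|}}<\kappa$. By Observation \ref{cover} and
Claim \ref{narrow}, Crucial Claim \ref{coherent} applies to $\QQ$ over $V_1$.
Claim \ref{amalgam} then gives a universal model in $\kappa^+$. By
\ref{trees}(2), every other theory falls under one of Claims \ref{long},
\ref{tp2} and \ref{sop1}. Finally, a simple theory satisfies
$\kappa(T)\le\aleph_0$ exactly when it is supersimple. \hfill$\Box$

\begin{Conclusion}
The following are equiconsistent over ZFC.
\begin{description}
\item{(a)} There is $\kappa$ with $o(\kappa)=\kappa^{++}$.
\item{(b)} $\aleph_\omega$ is a strong limit,
$2^{\aleph_\omega}=\aleph_{\omega+2}$, and the theories of size
$<\aleph_\omega$ with a universal model in $\aleph_{\omega+1}$ are exactly
the supersimple ones.
\end{description}
\end{Conclusion}

\begin{proof}
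From (a) we get Hypothesis \ref{hyp} with $n=2$ by \cite{Gi89}, and Theorem
\ref{main}(2) gives (b). Conversely, (b) includes a failure of the singular
cardinal hypothesis, which gives the consistency of (a) by \cite{Gi91}.
\end{proof}

\begin{Conclusion}
In all the models of Theorem \ref{main} there is a universal graph on
$\kappa^+$, and a universal $k$-uniform hypergraph on $\kappa^+$ for each
$k$. There is no universal triangle-free graph and no universal linear order
of that size.
\end{Conclusion}

\begin{proof}
Each of these classes has a complete model completion with quantifier
elimination. So the class has a universal member in $\kappa^+$ iff that
theory has a universal model in $\kappa^+$. For graphs and hypergraphs the
theory is supersimple. For the other two classes it is not simple.
\end{proof}

\end{document}
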